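\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand\Z{\mathbb Z}
\newcommand\cN{\mathcal N}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}

\begin{document}

\title[Pure point spectrum of Rudin--Shapiro Hamiltonians]{Almost sure pure point spectrum of Rudin--Shapiro Hamiltonians with mirror blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a finite real block which is not a palindrome, and form a potential by placing the block or its mirror image according to the signs of a Rudin--Shapiro sequence. We prove that for almost every element of the Rudin--Shapiro subshift the Schr\"odinger operator has pure point spectrum, with eigenfunctions of size $O(e^{-|n|^b})$ for every $b<1/2$. This holds at every nonzero coupling. The spectrum has Hausdorff dimension zero, and the transfer matrices reach the size $e^{c\sqrt n}$ at all but finitely many of its energies. The proof combines a trace map of logistic type, a decimation, and a parity argument which shows that resonances are rare.
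\end{abstract}

\maketitle

\section{Introduction}

A bounded potential $V:\Z\to\mathbb R$ defines a Schr\"odinger operator on $\ell^2(\Z)$,
$$(H\psi)_n=\psi_{n+1}+\psi_{n-1}+V(n)\psi_n.$$
The transfer matrix of a real word is
$$T(v_1\cdots v_m)=\begin{pmatrix}E-v_1&1\\-1&0\end{pmatrix}\cdots\begin{pmatrix}E-v_m&1\\-1&0\end{pmatrix}.$$
It acts on row vectors: with $T_n(E)=T(V(1)\cdots V(n))$, a solution of $H\psi=E\psi$ satisfies $(\psi_{n+1},\psi_n)=(\psi_1,\psi_0)T_n(E)$.

\subsection{Literature and background}

Periodic potentials have absolutely continuous spectrum, and independent random ones have pure point spectrum. Primitive substitutions give the standard intermediate examples. In the aperiodic case their spectrum has zero Lebesgue measure \cite{BG1,Le,LTWW}, so what has to be decided is whether it is singular continuous or pure point.

The three classical examples are the Fibonacci, Thue--Morse and Rudin--Shapiro sequences. The Fibonacci Hamiltonian has singular continuous spectrum and polynomially bounded transfer matrices on the spectrum; see \cite{DGY} and its references. The Thue--Morse Hamiltonian is singular continuous for generic elements of its hull \cite{HKS}, and its spectrum has dimension one \cite{LL}. Liu, Qu and Yao \cite{LQY} showed that it nevertheless comes close to localization. At a dense set of energies its transfer matrices grow like $e^{c\sqrt n}$, and a solution decays like $e^{-c\sqrt n}$ along a subsequence without being square summable. They call these energies pseudo-localized. Our starting point is the question of when such growth yields true localization.

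Much less is known about the Rudin--Shapiro subshift. The usual criteria for excluding eigenvalues need repetitions or long palindromes, and they do not apply to it \cite{Al,D1}. The physics literature contains evidence for weaker than exponential localization \cite{DJR} and an argument against localization \cite{KR}. Bovier and Ghez \cite{BG2} and Damanik \cite{D1} asked whether substitution potentials can have point spectrum. The survey \cite{D2} lists almost sure absence of eigenvalues in the Rudin--Shapiro case as open and expected.

\subsection{Main results}

For a word in the letters $\pm$, let a bar denote the exchange of $+$ and $-$. Put
\begin{equation}\label{RS}
P_0=Q_0=+,\qquad P_{n+1}=P_nQ_n,\qquad Q_{n+1}=P_n\bar Q_n.
\end{equation}
The Rudin--Shapiro subshift $\Omega\subset\{\pm\}^\Z$ consists of the sequences all of whose finite subwords occur in some $P_n$. It is minimal and has a unique invariant probability $\mathbb P$.

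Fix a real word $u=u_1\cdots u_\ell$ which differs from its mirror image $u_\ell\cdots u_1$. Define $V_\omega$ by placing on the sites $j\ell+1,\dots,j\ell+\ell$ the word $u$ if $\omega_j=+$, and its mirror image if $\omega_j=-$. Let $H_\omega$ be the corresponding operator. Its spectrum $\Sigma$ does not depend on $\omega\in\Omega$.

\begin{thm}\label{main}
For $\mathbb P$-almost every $\omega$, the operator $H_\omega$ has pure point spectrum. Every eigenfunction satisfies, for every $b<1/2$,
$$|\psi_n|\le C(\psi,b)\,e^{-|n|^b}.$$
\end{thm}

The growth found in \cite{LQY} at special energies is here the rule. Let $\chi=1.6956\ldots$ be the real root of $\chi^3=\chi^2+2$.

\begin{thm}\label{growth}
The set $\Sigma$ has Hausdorff dimension $0$. For all but finitely many $E\in\Sigma$ there are $c,C>0$ such that, for every $\omega$ and all large $n$,
$$e^{c\sqrt n}\le\max_{1\le k\le n}\|T_k(E)\|\le\exp\big(Cn^{\log_2\chi}\big).$$
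\end{thm}

\begin{rem}
(i) The word $u$ may be replaced by $\lambda u$ for any $\lambda\ne0$, so there is no condition on the coupling.

(ii) The simplest case is the two-valued potential
$$V(2j+1)=\lambda\omega_j,\qquad V(2j+2)=-\lambda\omega_j.$$
It inherits purely absolutely continuous diffraction from $\omega$ \cite{BaG}. Thus it has the diffraction type and the spectral type of a random potential, although its word complexity is linear. See \cite{DS} for a discussion of this pairing.

(iii) The mirror relation between the two blocks is essential to the proof. We do not settle the on-site potential $V(n)=\lambda\omega_n$. Nor do we claim that Theorem \ref{main} holds for every $\omega$.
\end{rem}

The table compares the three models.

\medskip
\begin{center}\small
\begin{tabular}{|c|c|c|c|}\hline
Model&Growth on the spectrum&$\dim_H\Sigma$&Spectral type\\\hline
Fibonacci&polynomial&in $(0,1)$&singular continuous\\\hline
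Thue--Morse&at most $e^{C\sqrt n}$&$1$&generically sing.\ continuous\\\hline
$H_\omega$&at least $e^{c\sqrt n}$ (Theorem \ref{growth})&$0$&almost surely pure point\\\hline
\end{tabular}
\end{center}
\medskip

\subsection{Ideas of the proof}

As in \cite{KKT,LQY}, we begin with a recursion for traces. The transfer matrices of $u$ and of its mirror image are conjugate by a quarter turn. Consequently the parallelogram identity behind the Rudin--Shapiro polynomials \cite{Ru} has a version for transfer matrices, and it forces growth. The same symmetry gives a recursion
$$\rho_{n+1}=r_n\rho_n(1-\rho_n),\qquad r_n\ge4.$$
This codes the energies of $\Sigma$ by binary digits, which are independent and fair under the density of states.

Next we decimate, in the spirit of real-space renormalization \cite{NN}. At each step half of the remaining sites are shown to carry a much smaller amplitude than their neighbours. Three logarithms control the step. Up to bounded errors, they evolve by integer matrices. The procedure can break down only when one of the three is close to zero, and we call this a resonance.

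The main difficulty is that no parameter is available to remove resonances. The matrices also depend on the current state, so the theory of independent random products does not apply. We replace the state by an integer vector through Dirichlet's theorem, so that a resonance becomes an exact zero. This passage is a familiar device; compare \cite[Section 3]{HLL}. The new observation is that our matrices preserve the vectors with three odd entries, and that six suitable digits bring any integer vector to a multiple of such a vector. Hence resonances have exponentially small probability.

Finally, the recursion can be solved at the edges of gaps. This lets us start the decimation on a fixed proportion of every band, and the martingale convergence theorem gives full measure.

\medskip
We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. We put $t_\pm=\max(\pm t,0)$. Matrix norms are Hilbert--Schmidt norms.

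Section \ref{s2} contains the algebra. Section \ref{s3} describes the bands and proves Theorem \ref{growth}. Section \ref{s4} sets up the decimation, Section \ref{s5} bounds the resonances, and Section \ref{s6} starts the decimation and proves Theorem \ref{main}.

\section{Preliminaries}\label{s2}

\subsection{Basic definitions and facts}

Let $\cN$ be the density of states measure, that is, the average of the spectral measures of $\delta_1,\dots,\delta_\ell$ over $\omega$. We use the following standard facts \cite{CL,J}.
\begin{itemize}
\item[(F1)] If $E\in\Sigma$, then $H_\omega\psi=E\psi$ has a nonzero bounded solution for some $\omega$.
\item[(F2)] $\cN$ has no atoms and its support is $\Sigma$. It is the weak limit of the normalized zero counting measures of $\tr T(v)$, for subwords $v$ of the potential with $|v|\to\infty$.
\item[(F3)] For each $\omega$, the spectral measures of $H_\omega$ are carried by the energies which have a nonzero polynomially bounded solution.
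\end{itemize}

Let $T_+,T_-$ be the transfer matrices of $u$ and of its mirror image. A word in $\pm$ and its transfer matrix are denoted by the same symbol. Define the polynomials
\begin{gather*}
p_n=\tfrac12\tr(P_nQ_n),\qquad q_n=\tfrac12\tr(P_n\bar Q_n),\\
X_n=\tfrac12\tr(P_n\bar P_n^{-1}),\qquad Y_n=\tfrac12\tr(Q_n\bar Q_n^{-1}),\qquad G_n=\tfrac12(X_n+Y_n).
\end{gather*}
With $U=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ one has the usual reflection identity $T_-=UT_+^{-1}U$. So $T_\pm$ have the same trace $2\tau$, and
\begin{equation}\label{level0}
G_0=1+\tfrac12(\tr T_+U)^2,\qquad p_0=2\tau^2-1,\qquad q_0=2\tau^2-G_0.
\end{equation}
If $G_0(E)=1$, then $T_+(E)=T_-(E)$. This happens for only finitely many $E$, because a word is determined by its polynomial transfer matrix. Put
$$\cO=\{E\in\mathbb R:\ q_0(E)<1,\ G_0(E)>1\}.$$

\subsection{Structures of $P_n$ and $Q_n$}

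For $E\in\cO$ let
$$J=(2-2q_0)^{-1/2}(T_+-T_-^{-1})=(2-2q_0)^{-1/2}(T_--T_+^{-1}).$$
Then $\tr J=0$, $\det J=1$ and $JT_-=T_+J$. Hence $J^2=-I$, and $\bar T=J^{-1}TJ$ for every word $T$ in $\pm$. From now on we use a real basis of determinant $\pm1$ in which $J$ is the rotation by $\pi/2$. This changes norms by factors which are bounded on compact subsets of $\cO$. In this basis $\bar T^{-1}$ is the transpose of $T$, so
$$2X_n=\|P_n\|^2,\qquad 2Y_n=\|Q_n\|^2,\qquad X_n,Y_n\ge1.$$
Moreover, for every $T$ of determinant one,
\begin{equation}\label{norm}
\|T\|^2=(\tr T)^2+(\tr TJ)^2-2.
\end{equation}
Put $\hat p_n=\frac12\tr(P_nQ_nJ)$, $\hat q_n=\frac12\tr(P_n\bar Q_nJ)$, and
$$\rho_n=1-\frac{p_nq_n}{G_n},\qquad r_n=\frac{(X_n+Y_n)^2}{X_nY_n}\ge4,\qquad g_n=\log G_n.$$
We call $p_n,q_n,\hat p_n,\hat q_n$ the traces of level $n$.

\begin{lemma}\label{algebra}
On $\cO$ we have
\begin{align}
p_{n+1}&=2p_nq_n-Y_n,&\hat p_{n+1}&=2p_n\hat q_n,&X_{n+1}&=2(p_n^2+\hat p_n^2)-1,\label{rowp}\\
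q_{n+1}&=2p_nq_n-X_n,&\hat q_{n+1}&=2q_n\hat p_n,&Y_{n+1}&=2(q_n^2+\hat q_n^2)-1,\label{rowq}
\end{align}
\begin{gather}
G_{n+1}=X_nY_n,\qquad \hat p_n\hat q_n=\rho_nG_n,\qquad \rho_{n+1}=r_n\rho_n(1-\rho_n),\label{logistic}\\
g_n\le g_{n+1}\le2g_n\le g_{n+2},\qquad \min(X_{n+1},Y_{n+1})\ge(r_n-2)/4.\label{ineq}
\end{gather}
The relations without hats extend to the closure of $\cO$.
\end{lemma}

\begin{proof}
We drop the index $n$. The last column of \eqref{rowp}, \eqref{rowq} is \eqref{norm}. For the other four formulas, apply $\tr(TT')=\tr T\,\tr T'-\tr(TT'^{-1})$ to the pairs
$$(PQ,P\bar Q),\quad(PQ,\bar PQ),\quad(PQ,P\bar QJ),\quad(JPQ,\bar PQ).$$
The subtracted traces are $2Y,2X,0,0$.

Since $QQ^t+\bar Q\bar Q^t=\|Q\|^2I$, we get $\|PQ\|^2+\|P\bar Q\|^2=\|P\|^2\|Q\|^2$. This says $G_{n+1}=XY$, and it implies $G\le G_{n+1}\le G^2$.

Next, $\hat p_0=\hat q_0=\tau\tr(T_+J)$ and $(\tr T_+J)^2=2-2q_0$. With \eqref{level0} this gives $p_0q_0+\hat p_0\hat q_0=G_0$. If $pq+\hat p\hat q=G$, then
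$$p_{n+1}q_{n+1}=XY-4pq(G-pq)=G_{n+1}-\hat p_{n+1}\hat q_{n+1}.$$
This proves the rest of \eqref{logistic}.

Write $X=\cosh s$, $Y=\cosh t$ with $s,t\ge0$. By the singular value inequalities, $X_{n+1}$ and $Y_{n+1}$ lie between $\cosh(s-t)$ and $\cosh(s+t)$. They have the same sum as these two numbers. Hence
$$G_{n+2}\ge\cosh(s-t)\cosh(s+t)=X^2+Y^2-1\ge G^2.$$
Finally, $2\cosh(s-t)\ge\max(X/Y,Y/X)\ge(r-2)/2$.
\end{proof}

All these relations are symmetric under the exchange of the two \emph{rows} $(p,\hat p,X)$ and $(q,\hat q,Y)$.

\subsection{Two facts on finite words}

\begin{lemma}\label{finite}
Let $v,v'$ be real words of length at least $2$.

(i) There is a set of at most $4|vv'|$ points with the following property. If $\epsilon$ is small and $\|T(vv')\|\le\epsilon\|T(v)\|\|T(v')\|$ at $E$, in the standard basis, then $E$ is within $C\epsilon$ of this set.

(ii) If $|\tr T(v)|\le1$ at $E$, then $\tr T(v)$ has a zero within $2|\tr T(v)|$ of $E$.
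\end{lemma}

\begin{proof}
Let $\Delta_{i,j}=\det(E-H|_{[i,j]})$. For a word of length $m$,
$$T=\begin{pmatrix}\Delta_{1,m}&\Delta_{1,m-1}\\-\Delta_{2,m}&-\Delta_{2,m-1}\end{pmatrix}.$$

(i) Let $k=|v|$, $m=|vv'|$, $i\in\{1,2\}$ and $j\in\{m-1,m\}$. By Cramer's rule, the products
$$\Delta_{i,k-1}\Delta_{k+1,j},\qquad\Delta_{i,k-1}\Delta_{k+2,j},\qquad\Delta_{i,k}\Delta_{k+2,j}$$
are $\pm\Delta_{i,j}$ times entries of $(E-H|_{[i,j]})^{-1}$. Also $\Delta_{i,k}\Delta_{k+1,j}=\Delta_{i,j}+\Delta_{i,k-1}\Delta_{k+2,j}$. These are all the products of an entry of $T(v)$ and an entry of $T(v')$. So $E$ is within $C\epsilon$ of an eigenvalue of one of the four matrices $H|_{[i,j]}$.

(ii) Since $\det T=1$, an off-diagonal entry, say $\Delta_{1,m-1}$, has modulus at least $1/2$. The function $\tr T/\Delta_{1,m-1}$ equals $E-v_m$ minus two diagonal entries of $(E-H|_{[1,m-1]})^{-1}$. On each interval between its poles it runs from $-\infty$ to $\infty$ with derivative at least $1$.
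\end{proof}

\section{Bands and growth of the transfer matrices}\label{s3}

\subsection{The coding of the spectrum}

\begin{lemma}\label{bands}
There are $d_n=2^{n+2}\ell$ closed intervals in $\overline\cO$ with disjoint interiors, called the bands of level $n$, each of which $\rho_n$ maps bijectively onto $[0,1]$. They cover $\Sigma$, and each has $\cN$-measure $1/d_n$. Their endpoints with $\rho_n=1$ are the zeros of $p_nq_n$, counted with multiplicity.

Each band of level $n$ contains two bands of level $n+1$, one at each end. On one of them $\rho_n\le1/2$, and on the other $\rho_n\ge1/2$.
\end{lemma}

\begin{proof}
By Floquet theory, $\{q_0<1\}$ has $\ell$ components, and each contains one component of $\{q_0\le-1\}$. By \eqref{level0}, the $\ell$ zeros of $\tau$ lie in the latter set. There is one in each component: this is clear for $u=0$, and it persists by continuity along $tu$, $0\le t\le1$.

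Now $\rho_0=2\tau^2(1-q_0)/G_0$. On the closure of each component of $\{q_0<1\}$ this function is nonnegative. It vanishes at both ends and at the zero of $\tau$, and it equals $1$ at the two zeros of $q_0$. This gives $4\ell$ intervals, each running from a zero of $\rho_0$ to the nearest point on that side where $\rho_0=1$.

Suppose that $d_n$ such intervals are given for $\rho_n$. For $0<c<1$, the polynomial $p_nq_n-(1-c)G_n$ has degree $d_n$, so it has exactly one root in each. This gives bijectivity. Letting $c\to1$ gives the statement on zeros. By \eqref{logistic}, $\rho_{n+1}$ is nonnegative on each band, vanishes at its ends, and is at least $1$ where $\rho_n=1/2$. This produces the next level. The remaining claims follow from (F2).
\end{proof}

The \emph{$n$-th digit} of $E$ is $0$ or $1$ according as its band of level $n+1$ has $\rho_n\le1/2$ or $\rho_n\ge1/2$. It is ambiguous for only countably many $E$.

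On a band of level $n\ge1$, Lemma \ref{algebra} gives $|p_n|,|q_n|\le2G_{n-1}$ and $\min(\hat p_n^2,\hat q_n^2)\le G_n\le G_{n-1}^2$. Thus $\min(X_{n+1},Y_{n+1})\le10G_{n-1}^2$. Since $r_n=4G_n^2/G_{n+1}$, it follows that
\begin{equation}\label{upper}
G_{n+2}\le20\,G_{n+1}G_{n-1}^2,\qquad r_{n-1}^2r_nr_{n+1}\ge G_{n-1}^2.
\end{equation}

\subsection{Lengths of the bands}

Fix a compact interval $\cK\subset\cO$. Constants may depend on $\cK$. By \eqref{ineq}, $g_n\gtrsim2^{n/2}$ on $\cK$.

\begin{lemma}\label{local}
Let $E\in\cK$ lie in bands of all levels, let $n$ be large, and put $g=g_n(E)$.

(i) A band of level $n$ containing $E$ has length at least $e^{-Cg}$.

(ii) For every $\Gamma$ there is $j=j(\Gamma)\ge1$ such that a band of level $n+j$ containing $E$ has length at most $e^{-\Gamma g}$. On this band the traces and the numbers $X,Y$ of levels at most $n$ vary by at most $e^{-\Gamma g}$.

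In particular $E\in\Sigma$.
\end{lemma}

\begin{proof}
Any piece of the potential inside a block of level $n+1$ is a union of at most two blocks of each lower level and two pieces shorter than $\ell$. By \eqref{ineq}, its transfer matrix at $E$ has norm at most $e^{Cg}$. By telescoping, the quantities in (ii) and $\rho_n$ are $e^{C_0g}$-Lipschitz within distance $e^{-C_0g}$ of $E$. This proves (i).

Let $E'$ lie in the band of level $n+j$, within distance $e^{-(C_0+1)g}$ of $E$. Then $g_n(E')\ge g/2$, so $g_{n+j-1}(E')\ge2^{j/2-2}g$. By \eqref{upper}, there is $k$ with $|k-n-j|\le1$ and $\log r_k(E')\ge2^{j/2-3}g$. Now
$$\min(X_k,Y_k)\le G_{k+1}/G_k=4X_{k-1}Y_{k-1}/r_k.$$
By Lemma \ref{finite}(i), $E'$ lies within $C\exp(-2^{j/2-4}g)$ of a fixed set of $O(2^{n+j})$ points. These $E'$ form an interval containing $E$. For large $j$ this interval is therefore the whole band, and (ii) follows. Since bands have positive measure, $E\in\Sigma$.
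\end{proof}

\noindent{\bf Proof of Theorem \ref{growth}.}
The set $\Sigma\setminus\cO$ is finite. By Lemma \ref{local}, $\Sigma\cap\cK$ is covered by $O(2^n)$ intervals of length $\exp(-c2^{n/2})$. Hence $\dim_H\Sigma=0$.

For $E\in\Sigma\cap\cO$, \eqref{ineq} and \eqref{upper} give $2^{m/2}\lesssim g_m\lesssim\chi^m$. The interval $[1,n]$ contains two consecutive blocks of a level $m$ with $2^m\sim n$, and this gives the lower bound. Cutting $[1,k]$ into at most two blocks of each level gives the upper bound.
\hfill$\Box$

\section{Decimation}\label{s4}

In this section $E\in\Sigma\cap\cO$ is fixed, and implied constants are absolute unless stated otherwise. We also fix $\zeta\in(1,\sqrt2)$ and a large constant $\mu_0=\mu_0(\zeta)$, and we put $\mu_i=\mu_0\zeta^i$.

\subsection{Markings}

By \eqref{RS} and compactness, each $\omega$ can be cut, compatibly for all $n$, into blocks which belong alternately to $\{P_n,\bar P_n\}$ and $\{Q_n,\bar Q_n\}$. Multiply the solution vector by $J^{-1}$ on the barred blocks. Up to irrelevant signs, it is then propagated by a chain
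$$\cdots P_nJ^{*}Q_nJ^{*}P_nJ^{*}Q_n\cdots.$$
The exponent $*\in\{0,1\}$ at a junction is its \emph{flip}. A junction is \emph{inner} if it follows $P_n$, and \emph{outer} if it follows $Q_n$.

The inner flips alternate: flip $0$ makes a block $P_{n+1}$, and flip $1$ makes a block $Q_{n+1}$. The outer junctions are the junctions of level $n+1$. Since $Q_{n+1}=P_nJ^{-1}Q_nJ$, the two values of the flip following $Q_{n+1}$ exchange their names when we change level. Such factors $J$ at the end of a block affect no norm. Both values occur among any four consecutive junctions of the same kind.

A \emph{marking} of level $n$ consists of
\begin{itemize}
\item one of $P_n,Q_n$, called the \emph{marked block};
\item one of its two ends, called the \emph{anchor};
\item a \emph{preferred value} of the flip at the anchor;
\item a nonzero column vector $\xi$.
\end{itemize}
Read the chain in the direction in which the anchor precedes the marked block, inverting the matrices if necessary. Let $F$ be the marked block. Let $D$ be the other block, multiplied on the right by $J$ if the preferred value is $1$. The chain becomes
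$$\cdots FD_{\theta'}FD_\theta F\cdots,\qquad D_{(e,f)}=J^eDJ^f,$$
where $f=0$ now means the preferred value. Put $t_\theta=\frac12\tr(FD_\theta)$. Up to sign these are the four traces of level $n$, and
\begin{equation}\label{pairs}
\{|t_{00}t_{11}|,\ |t_{01}t_{10}|\}=\{(1-\rho_n)G_n,\ \rho_nG_n\}.
\end{equation}
Which is which depends only on the preferred value.

Call the occurrences of $F$ \emph{sites}. If $\Psi_j$ is the solution vector at the beginning of site $j$, put $\phi_j=\Psi_j\xi$. Define
$$\eta=F^{-1}\xi,\qquad B_\theta=\det(\eta,D_\theta\xi),\qquad
\varepsilon(\theta',\theta)=\frac{\det(\eta,D_{\theta'}FD_\theta\xi)}{B_{\theta'}B_\theta}.$$
We only consider markings with all $B_\theta\ne0$. Then two consecutive values of $\phi$ determine the solution. Apply the identity $\det(v',\xi)v+\det(\xi,v)v'=\det(v',v)\xi$ to $v'=D_{\theta'}^{-1}\eta$ and $v=FD_\theta\xi$. At a site between $D_{\theta'}$ and $D_\theta$ it gives
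\begin{equation}\label{jacobi}
\frac{\phi_{j-1}}{B_{\theta'}}+\frac{\phi_{j+1}}{B_\theta}=\varepsilon(\theta',\theta)\,\phi_j.
\end{equation}
By the Cayley--Hamilton theorem, $\varepsilon(\theta,\theta)=2t_\theta/B_\theta$.

We write $\theta'=(e',f)$ and $\theta=(e,f')$, so that $f$ is the flip at the anchor of the site. We regard $\varepsilon$ as a function of all sixteen values of $(e',f,e,f')$, whether they occur or not. Define
\begin{gather*}
a=\Big|\log\Big|\frac{B_{00}}{B_{10}}\Big|\Big|,\qquad\beta=\log\Big|\frac{B_{01}}{B_{00}}\Big|,\qquad Z=\log\frac{|B_{01}B_{10}|}{|\xi|^2|\eta|^2},\\
L=2\log|\xi|-|\beta|,\qquad R=2\log|\eta|-a,\qquad\Lambda=\log\frac{|B_{00}B_{10}|}{|\eta|^2},\qquad A=L-\beta.
\end{gather*}
As we shall see, $e^{-L},e^{-R},e^{-\Lambda}$ measure the effect on $\varepsilon$ of the flips $f,e,e'$. The \emph{state} of the marking is the vector
$$x=(R-A,\ \Lambda-A,\ a).$$
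We abbreviate
$$S=\min(R,\Lambda),\quad M=\max(R,\Lambda),\quad\delta=M-S,\quad\alpha=S-A,\quad W=\delta+2\alpha.$$
Directly from the definitions,
\begin{equation}\label{ZW}
\Lambda-L=Z+2\beta_-,\qquad W=(R-L)+Z+2\beta_+.
\end{equation}

The marking is \emph{$\mu$-regular} if
\begin{equation}\label{regular}
R-L,\ \ Z,\ \ \alpha+a\ \ge\ \mu,\qquad\qquad\delta,\ \ Z+M-\Lambda\ \ge\ \sqrt2\,\mu,
\end{equation}
and some value of $\varepsilon$ with $f=0$ has modulus at most $e^{-L}/4$. In that case $S-L\ge\mu$ and $W\ge2\mu$. The marking is \emph{$\mu$-clear} if it is $\mu$-regular and $a,|\alpha|\ge\mu$. The \emph{near flip} of a site is $e$ if $R<\Lambda$, and $e'$ otherwise.

\begin{lemma}\label{select}
Let a marking of level $n$ be $\mu$-regular, with $\mu\ge\mu_0$.

(i) There is a unique $s\in\{0,1\}$ such that
$$|\varepsilon|\ \begin{cases}\sim e^{-L}&\text{if }f=1,\\\sim e^{-S}&\text{if $f=0$ and the near flip is $1-s$},\\\lesssim e^{-S-\mu/4}&\text{if $f=0$ and the near flip is $s$}.\end{cases}$$
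Sites of the last kind are called selected.

(ii) If $j'<j<j''$, where $j',j''$ are consecutive selected sites, then every solution satisfies $|\phi_j|\lesssim e^{-\mu/2}\max(|\phi_{j'}|,|\phi_{j''}|)$.

(iii) Given the preferred value, $s$ and the $n$-th digit of $E$ determine each other. The three traces other than $t_{s0}$ have modulus $\gtrsim e^{\mu/2}$. Up to $O(1)$,
\begin{equation}\label{read}
a=\Big|\log\Big|\frac{t_{1-s,1}}{t_{s1}}\Big|\Big|,\quad\alpha=\log\Big|\frac{t_{1-s,1}}{t_{1-s,0}}\Big|,\quad M-A+a=\log|t_{s1}t_{1-s,0}|=g_n.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\det(v,Jv)|=|v|^2$ for every vector $v$. Hence
\begin{equation}\label{pyth}
B_{0f}^2+B_{1f}^2=|\eta|^2|DJ^f\xi|^2,\qquad B_{e0}^2+B_{e1}^2=|\xi|^2|D^{-1}J^{-e}\eta|^2,
\end{equation}
and $|B_{00}B_{11}-B_{01}B_{10}|=|\xi|^2|\eta|^2$. The last identity says
\begin{equation}\label{product}
B_{00}B_{11}=B_{01}B_{10}(1\pm e^{-Z}).
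\end{equation}
By the Pl\"ucker identity, replacing $\theta_1$ by $\theta_2$ changes $\varepsilon$ by
$$\pm\frac{\det(D_{\theta_1}^{-1}\eta,D_{\theta_2}^{-1}\eta)}{B_{\theta_1}B_{\theta_2}}\quad\text{or}\quad\pm\frac{\det(D_{\theta_1}\xi,D_{\theta_2}\xi)}{B_{\theta_1}B_{\theta_2}},$$
according as the replacement is made in the first or the second argument. By \eqref{pyth} and \eqref{product}, changing a single flip therefore changes $\varepsilon$ by the following amounts:
$$f:\ \text{between }0.9e^{-L}\text{ and }2.1e^{-L};\qquad e:\ \sim e^{-R};$$
$$f':\ \lesssim e^{-R-Z};\qquad e'\ (\text{when }f=0):\ e^{-\Lambda}.$$
So all values with $f=0$ have modulus at most $e^{-L}/2$, and those with $f=1$ have modulus $\sim e^{-L}$. When $f=0$, the near flip has effect $\sim e^{-S}$, and the other two have effect $O(e^{-S-\mu})$.

Give site $j$ the weight $w_j=e^{-S}$ if $f=0$ there, and $w_j=e^{-L}$ otherwise. We have $B_{e0}^2\ge e^{R+\Lambda}$. By \eqref{ZW} and \eqref{product}, $B_{ef}^2\gtrsim e^{R+L+Z}$ for all $e,f$. Thus the coefficient $B$ between sites $j$ and $j+1$ satisfies
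\begin{equation}\label{hop}
B^2w_jw_{j+1}\gtrsim e^{\min(\delta,Z)}\ge e^\mu.
\end{equation}
With $y_j=\sqrt{w_j}\,|\phi_j|$, equation \eqref{jacobi} gives
\begin{equation}\label{dominance}
(|\varepsilon|/w_j)\,y_j\lesssim e^{-\mu/2}(y_{j-1}+y_{j+1}).
\end{equation}
If all values with $f=0$ had modulus at least $e^{-S-\mu/4}$, then \eqref{dominance} would exclude nonzero bounded solutions for every $\omega$. This contradicts (F1), and (i) follows. For (ii), apply \eqref{dominance} where $y$ is largest strictly between $j'$ and $j''$, and note that $w_j\ge e^{-S}$.

Finally, $2t_\theta=B_\theta\varepsilon(\theta,\theta)$ gives
$$|t_{e1}|\sim|B_{e0}|e^{-A},\qquad|t_{1-s,0}|\sim|B_{1-s,0}|e^{-S},\qquad|t_{s0}|\lesssim|B_{s0}|e^{-S-\mu/4}.$$
Here $|B_{00}B_{10}|=e^{R+\Lambda+a}$. So $|t_{s0}t_{1-s,1}|$ is much the smaller of the two products in \eqref{pairs}. This proves (iii).
\end{proof}

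\subsection{The successor of a marking}

A regular marking of level $n$ has a \emph{successor} of level $n+1$. We keep every other site, with the same numbers $\phi_j$. The new marked block is the block of level $n+1$ which contains a kept site.

\emph{Outer anchor.} Here $e'\ne e$ at every site. Keep the sites with near flip $s$. Keep the anchor and its preferred value.

\emph{Inner anchor.} Here $f$ alternates. Keep the sites with $f=0$. The new anchor is the junction of the near flip, with preferred value $s$.

In both cases the selected sites are exactly the new sites whose anchor has the preferred value. So consecutive selected sites are at most $8$ sites apart.

\begin{lemma}\label{step}
Let a marking be $\mu$-regular, with $\mu\ge\mu_0$. Up to $O(1)$, its successor has the state
\begin{equation}\label{map}
x'=\begin{cases}\big(M-A+(1+\sigma)a-2\alpha_-,\ \ M-A+(1-\sigma)a,\ \ |\alpha|\big)&\text{(outer anchor)},\\[2pt]
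\big(\delta+\sigma a,\ \ W+a,\ \ a\big)&\text{(inner anchor)}.\end{cases}
\end{equation}
Here $\sigma=\pm1$ is determined by $s$, the kind of the anchor, and the signs of $R-\Lambda$ and $|B_{00}|-|B_{10}|$. It changes with $s$. If the marking is $\mu$-clear, its successor is $\zeta\mu$-regular.
\end{lemma}

\begin{proof}
Relations between logarithms are meant up to $O(1)$. By the definition of $\varepsilon$, each new coefficient $B'$ is the product of two old ones and of the value of $\varepsilon$ at the discarded site.

\emph{Outer anchor.} Let $e$ be the flip which follows a kept site, and define $\sigma$ by $B_{e0}^2=\exp(R+\Lambda+a+\sigma a)$. Then $\xi'=\xi$. By Lemma \ref{select}(i), \eqref{pyth} and \eqref{product},
$$|B'_{0f}|\sim|B_{e0}B_{1-e,f}|e^{-S},\qquad|B'_{1f}|\sim|B_{e0}B_{1-e,f}|e^{-A},\qquad|\eta'|^2\sim B_{e0}^2e^{-A}.$$
Therefore $\beta'=\beta$, $L'=L$, $A'=A$, $a'=|\alpha|$, and
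$$R'=M+(1+\sigma)a-2\alpha_-,\qquad\Lambda'=M+(1-\sigma)a.$$
Suppose that the marking is $\mu$-clear. Both $\delta'$ and $M'-M$ are at least $2\min(a,\alpha+a)\ge2\mu$. Both $R'-L'$ and $\alpha'+a'$ are at least
$$S'-S\ge\delta-2\alpha_-=\min(\delta,W)\ge\sqrt2\,\mu.$$
By \eqref{ZW}, $Z'=Z+\Lambda'-\Lambda\ge Z+M-\Lambda\ge\sqrt2\mu$, and $Z'+M'-\Lambda'\ge M'-M\ge2\mu$.

\emph{Inner anchor.} Before any change of direction, the new marked block is $DF$, and the vectors at its ends are $D\xi$ and $\eta$. We have
$$|D\xi|^2\sim e^{\Lambda+a},\qquad|\eta|^2=e^{R+a},\qquad|B'_{e_1e_2}|\sim|B_{e_10}B_{e_20}|e^{-A}.$$
After moving the anchor, $|\xi'|^2\sim e^{S+a}$ and $|\eta'|^2\sim e^{M+a}$. Also $a'=a$ and $\beta'=\log|B_{1-s,0}/B_{s0}|=:\sigma a$. Therefore
$$L'=S,\quad A'=S-\sigma a,\quad R'=M,\quad\Lambda'=S+W+(1-\sigma)a,\quad Z'=W.$$
Suppose that the marking is $\mu$-clear. Then $R'-L'$ and $\alpha'+a'$ are at least $\min(\delta,W)\ge\sqrt2\mu$. Moreover $Z'\ge2\mu$, and $\delta'=|2\alpha+(1-\sigma)a|\ge2\mu$.

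In both cases \eqref{regular} holds with $\zeta\mu$, because $\zeta<\sqrt2$ and $\mu_0$ is large. It remains to check the condition on $\varepsilon'$. Eliminating the two neighbours of a selected site from \eqref{jacobi} changes its value of $\varepsilon$ by two terms of the form $(B^2\varepsilon_{\rm neighbour})^{-1}$. By \eqref{hop} these are $O(e^{-S-\mu})$. So $|\varepsilon'|\lesssim e^{-S-\mu/4}$, which is less than $e^{-L'}/4$.
\end{proof}

The \emph{label} of a marking records the marked block, the anchor, the preferred value, and the signs of $R-\Lambda$, $\alpha$ and $|B_{00}|-|B_{10}|$. Formula \eqref{map} reads
$$x'=\Phi x+O(1),$$
where $\Phi$ is a nonsingular integer matrix determined by the label and the digit. Given the label, choosing the digit is the same as choosing $s$, or choosing $\sigma$.

\begin{rem}\label{compare}
For a clear marking, the label and the digit determine the next label, except for the signs of $R'-\Lambda'$ and $\alpha'$. These two are read from $x'$. Now consider two energies with the same digits, whose markings have equal labels and states at distance $O(1)$. By induction, after $t$ steps their states are at distance at most $C^{t+1}$ and their labels agree. This lasts as long as both markings stay clear and one of them has $\delta,|\alpha|>2C^{t+1}$.
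\end{rem}

\begin{lemma}\label{anchor}
Consider a clear marking.

(i) If its anchor is outer, the next anchor is outer for one value of $s$ and inner for the other.

(ii) If its anchor is inner and $\alpha>0$, then for some value of $s$ one of the next two anchors is outer.
\end{lemma}

\begin{proof}
An anchor is inner exactly when it is the right end of $P$ or the left end of $Q$. In (i) the side of the anchor is unchanged, while $s$ decides whether the new marked block is $P_{n+1}$ or $Q_{n+1}$.

In (ii) the next anchor does not depend on $s$. Suppose that it is inner. Its preferred value $s$ then decides whether the marked block of level $n+2$ is $P_{n+2}$ or $Q_{n+2}$. Since $\Lambda'-R'=2\alpha+(1-\sigma)a+O(1)>0$ for both values of $s$, the side of the anchor of level $n+2$ does not depend on $s$.
\end{proof}

\subsection{Decay of solutions}

Call $E$ \emph{good} if it has a marking whose $i$-th successor is $\mu_i$-clear for every $i\ge0$.

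\begin{prop}\label{decay}
Let $E$ be good and $\omega\in\Omega$. For every polynomially bounded solution of $H_\omega\psi=E\psi$ there are $c,C>0$ with $|\psi_n|\le C\exp(-c|n|^{\log_2\zeta})$.
\end{prop}

\begin{proof}
Let $\mathcal L_0\cong\Z$ be the set of sites of the first marking, and let $\mathcal L_{i+1}$ be the set of sites selected by its $i$-th successor. These sets decrease. The spacing in $\mathcal L_i$ is at least $2^i$, so their intersection has at most one point $j_*$.

Let $j\in\mathcal L_i\setminus\mathcal L_{i+1}$. By Lemma \ref{select}(ii) there is $j'\in\mathcal L_{i+1}$ with
$$|j-j'|\le8\cdot2^i,\qquad|\phi_j|\le e^{-\mu_i/3}|\phi_{j'}|.$$
Iterate this step. If the iteration does not stop, the polynomial bound gives $\phi_j=0$. Otherwise it ends at $j_*$, and its last index $i$ satisfies $16\cdot2^i\ge|j-j_*|$. Then $|\phi_j|\le e^{-\mu_i/3}|\phi_{j_*}|$, which is the required rate. Between the sites $j$ and $j+1$ we have $|\psi_n|\le C(|\phi_j|+|\phi_{j+1}|)$, where $C$ depends on $E$ and the first marking.
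\end{proof}

\section{Resonances are rare}\label{s5}

\begin{prop}\label{rare}
There is $i_0=i_0(\zeta,\cK)$ with the following property. Let $I\subset\cK$ be a band of large level $n$. Suppose that each $E\in I\cap\Sigma$ has a marking of level $n$ whose $i$-th successor is $\mu_i$-clear for all $i<i_0$. Then the energies of $I\cap\Sigma$ which are not good can be covered by bands of total measure at most $\cN(I)/2$.
\end{prop}

\begin{proof}
For $i\ge i_0$, let $\mathcal F_i$ be the set of $E\in I\cap\Sigma$ whose $i$-th successor is the first which fails to be $\mu_i$-clear. This successor is $\mu_i$-regular, so one coordinate of its state has modulus less than $\mu_i$.

Put $k=\lfloor\epsilon i\rfloor$, where $\epsilon>0$ is small, and $m=n+i-k$. Let $j=j(1)$ be given by Lemma \ref{local}. Divide $\mathcal F_i$ into classes according to the band of level $m+j$ and the label at level $m$. Each band carries at most $64$ classes.

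Fix a class, and let $x$ be the state at level $m$ of one of its members. By \eqref{read} and Lemma \ref{local}, every member has the state $x+O(1)$ at level $m$, and
$$|x|\gtrsim g_m\gtrsim2^{(i-k)/2}.$$
If $\epsilon$ is small and $i_0$ is large, Remark \ref{compare} applies, since $C^k$ is much smaller than $\mu_{i-k}$. Thus, within the class, the label at level $m+t$ is a function of the earlier digits for $0\le t<k$. Let $\Phi_t$ be the matrix used at that level. For each member, some coordinate of $\Phi_{k-1}\cdots\Phi_0x$ has modulus at most $\mu_i+C^k$. We may assume that the rows of this product have $\ell^1$-norm at most $C^k$.

Let $\nu_0=\lceil4C^k\rceil$. By Dirichlet's theorem there are an integer $1\le\nu\le\nu_0^3$ and a nonzero $z\in\Z^3$ such that $\nu x/|x|_\infty$ is within $1/\nu_0$ of $z$ in each coordinate. Put $z_t=\Phi_{t-1}\cdots\Phi_0z$, which is never the zero vector. For each member, some coordinate of $z_k$ has modulus at most
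$$\frac14+\frac{\nu_0^3(\mu_0\zeta^i+C^k)}{|x|_\infty}.$$
Since $\zeta<\sqrt2$, this is less than $1$ for small $\epsilon$ and large $i_0$. So \emph{$z_k$ has a zero coordinate}.

Call an integer vector \emph{odd} if it is a power of $2$ times a vector with three odd entries. Modulo $2$, the matrices in \eqref{map} act by
\begin{equation}\label{mod2}
(v_1,v_2,v_3)\mapsto\begin{cases}(v_1,v_1,v_2)\ \text{ or }\ (v_2,v_2,v_1)&\text{(outer anchor)},\\(v_1+v_2+v_3,\ v_1+v_2+v_3,\ v_3)&\text{(inner anchor)}.\end{cases}
\end{equation}
The choice in the first line depends only on the label. Odd vectors stay odd. So no $z_t$ with $t\le k$ is odd for a member of the class.

\smallskip
\noindent{\bf Claim:} Let $j\le t\le k-6$. Given the digits before level $m+t$, there is a string of six further digits which no member of the class has.

\smallskip
\noindent$\lhd$ We choose digits so as to make the vector odd. If no member has the digits chosen so far, we are done.

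First we reach an outer anchor in at most three steps. At an inner anchor, the choice $\sigma=1$ makes the next $\alpha$ positive. Then Lemma \ref{anchor}(ii) applies.

At an outer anchor, divide the current vector by the largest possible power of $2$, and call the result $v$. There are three cases.

(a) $v_1$ and $v_2$ are odd. Then the next vector is odd.

(b) $v_1\not\equiv v_2$. The next vector is $(1,1,0)$ or $(0,0,1)$ modulo $2$, independently of the digit. By Lemma \ref{anchor}(i), we can choose the digit so that the next anchor is outer in the first case and inner in the second. By \eqref{mod2}, one more step gives an odd vector.

(c) $v_1,v_2$ are even and $v_3$ is odd. By \eqref{map}, the next vector is even, and its first two entries differ by $2$ modulo $4$. Choose the digit so that the next anchor is outer. We are then in case (b).

At most six steps have been used.\hfill$\rhd$

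\smallskip
All bands of a given level have the same measure. Hence $\mathcal F_i$ is covered by bands of total measure at most
$$64\,(63/64)^{\lfloor(k-j)/6\rfloor}\,\cN(I).$$
The sum over $i\ge i_0$ is at most $\cN(I)/2$ when $i_0$ is large.
\end{proof}

\section{Gap edges and pure point spectrum}\label{s6}

It remains to find, at bounded depth inside every band, a band to which Proposition \ref{rare} applies.

\subsection{The traces at an edge}

An \emph{edge} of level $k$ is the endpoint of a band of level $k$ at which $\rho_k=1$. It is an endpoint of bands of all higher levels, and $\rho_j=0$ there for $j>k$. Edges in $\cK$ belong to $\Sigma$, by Lemma \ref{local}.

At an edge $p_kq_k=0$. By the symmetry of the rows we assume that $q_k=0$. Then $|\hat q_k|\ge1$. Define functions of the energy by $\kappa_{k+1}=X_k$ and, for $j>k$,
$$(h_j,\kappa_{j+1})=\begin{cases}(|\hat p_j|,X_j)&j-k\text{ odd},\\(|\hat q_j|,Y_j)&j-k\text{ even}.\end{cases}$$
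By induction from \eqref{rowp} and \eqref{rowq}, the following holds at the edge for $j>k$. One row of level $j$ has hatted trace $0$ and plain trace $\pm\kappa_j$. The other row has hatted trace $\pm h_j$ and plain trace $\pm\gamma_j$, where $\gamma_j=G_j/\kappa_j$. Moreover
\begin{equation}\label{cheb}
h_{k+1}=2|p_k\hat q_k|,\qquad h_{j+1}=2\kappa_jh_j,\qquad\kappa_{j+2}=2\kappa_j^2-1.
\end{equation}
The identity $G_{j+1}=X_jY_j$ becomes $\kappa_j^2+\gamma_j^2+h_j^2-1=\kappa_{j+1}(2\kappa_j\gamma_j-\kappa_{j+1})$, that is,
\begin{equation}\label{quadric}
(\gamma_j-\kappa_j\kappa_{j+1})^2=(\kappa_j^2-1)(\kappa_{j+1}^2-1)-h_j^2.
\end{equation}

\begin{lemma}\label{edge}
Every band $I\subset\cK$ of large level $n$ contains an edge of a level $k\in(n,n+C]$ at which $r_{k-1}\ge e^{cg_k}$.
\end{lemma}

\begin{proof}
We first find an edge $E_1$ at which $p_k$ and $q_k$ are not both too small. Let $g$ be the minimum of $g_n$ on $I\cap\Sigma$. By Lemma \ref{local}, $|I|\ge e^{-Cg}$, and for a fixed $j$ the bands of level $n+j$ cover at most half of $I$. So two bands of some level $k\le n+j$, with a common parent in $I$, are separated by a gap of length at least $2^{-j-1}|I|$.

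Let $E_1$ be an endpoint of this gap. It is an edge of level $k$, say with $q_k=0$. Now put $g=g_k(E_1)$. By Lemmas \ref{bands} and \ref{local}(i), $E_1$ is a simple zero of $p_kq_k$, and all other zeros are at distance at least $e^{-Cg}$. Lemma \ref{finite}(ii) gives $|p_k(E_1)|\ge e^{-Cg}$.

Put $I_j=\min\big(1,h_j/(\kappa_j\kappa_{j+1})\big)$. By \eqref{cheb}, $I_j(E_1)$ does not decrease with $j$. So $I_j(E_1)\ge e^{-C_1g}$ for all $j>k$. By \eqref{ineq}, $4X_kX_{k+1}\ge Y_k$, so $\max(\kappa_{k+1},\kappa_{k+2})\gtrsim e^{g/2}$. Hence, for all $j>k$ of one parity,
\begin{equation}\label{kappa}
\log\kappa_j(E_1)\gtrsim2^{(j-k)/2}g.
\end{equation}

Take $j_0\ge k+2$ of that parity, and put $k'=j_0+C_2$, where $C_2\ge3$ is an odd constant. Let $E_2$ be the other endpoint of the band of level $k'$ which contains $E_1$. It is an edge of level $k'$. By Lemma \ref{local}(ii) we can fix $C_2$, independently of $j_0$, so that $I_{j_0}$ and $\kappa_{j_0}$ change by at most a factor $2$ from $E_1$ to $E_2$.

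At $E_2$ we have $\rho_j\le1/2$ for $k<j<k'$. For these $j$, \eqref{logistic} gives
$$\rho_j\le\rho_{j+1}/2,\qquad\rho_jG_j\le\rho_{j+1}\min(X_j,Y_j).$$
Let $j_0\le j\le k'-2$, so that $\rho_j\le1/4$. Assume that $j-k$ is odd; the other case is symmetric. Then
$$q_j=Y_{j-1}-2\rho_{j-1}G_{j-1}\in[\kappa_j/2,\kappa_j],\qquad|\hat q_j|=\rho_jG_j/h_j\le\kappa_{j+1}/h_j\le1/I_j.$$
So $h_{j+1}\ge\kappa_jh_j$ and $\kappa_j^2/4\le\kappa_{j+2}\le4\kappa_j^2/I_j^2$. Since $X_{j+1}\ge h_j^2$ and $Y_{j+1}=\kappa_{j+2}$, it follows that
$$I_{j+1}\ge I_j^3/4,\qquad r_{j+1}\ge X_{j+1}/Y_{j+1}\ge I_j^4\kappa_{j+1}^2/4.$$
Iterating up to $j=k'-2$, we get $r_{k'-1}(E_2)\ge e^{-C_3g}\kappa_{j_0}(E_1)$, where $C_3$ does not depend on $j_0$. By \eqref{kappa}, this exceeds $e^g$ when $j_0-k$ is a large constant. Since $g_{k'}(E_2)\lesssim g$, the edge $E_2$ is as required.
\end{proof}

\subsection{Starting the decimation}

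\begin{prop}\label{start}
Every band $I\subset\cK$ of large level $n$ contains a band of level at most $n+C$ which satisfies the hypothesis of Proposition \ref{rare}.
\end{prop}

\begin{proof}
\emph{Step 1: sizes at the edge.} Let $E_*$ be the edge of Lemma \ref{edge}, say with $q_k=0$, and put $g=g_k(E_*)$. By \eqref{ineq}, $X_k\ge e^{cg}$. Also $|p_k|=|X_{k-1}-Y_{k-1}|\ge G_{k-1}$. Hence
$$X_{k+1}\ge p_k^2\ge G_k,\qquad1\le\hat q_k^2\le Y_{k+1}\le2X_kY_k\le4X_kX_{k+1}.$$
Write $\kappa_j=\cosh m_j$ with $m_j>0$. By \eqref{cheb}, $m_{j+2}=2m_j$, and the number
$$e^{-w}=\frac{h_j}{\sinh m_j\,\sinh m_{j+1}}$$
does not depend on $j$. Its value at $j=k+1$ shows that $e^{-Cg}\le e^{-2w}\lesssim1/X_k$. So $w\sim g$, and also $m_{k+1},m_{k+2}\gtrsim g$.

Therefore there is $j_1\le k+C$ such that $m_j\ge3w$ for all $j\ge j_1$. For these $j$, \eqref{quadric} gives
\begin{equation}\label{sizes}
\kappa_j\sim e^{m_j},\qquad h_j\sim e^{m_j+m_{j+1}-w},\qquad\gamma_j\sim e^{\pm w}h_j.
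\end{equation}

\emph{Step 2: a clear marking.} Let $j=j_1$. By Lemma \ref{local}, there is a band $I'\subset I$ of level $j+C$, containing $E_*$, on which the traces and $X,Y$ of level $j$ vary by at most $1$.

For $E\in I'\cap\Sigma$ define a marking of level $j$ as follows. Mark $P_j$ if $j-k$ is odd, and $Q_j$ otherwise, so that $\|F\|^2\sim e^{m_{j+1}}$. Anchor it at its inner end. The two values of the inner flip correspond to the two rows. Prefer the row whose hatted trace vanishes at $E_*$. Then, for one value $e$ of the other flip,
$$|t_{e0}|\le1,\qquad|t_{1-e,0}|\sim\kappa_j,\qquad|t_{e1}|\sim\gamma_j,\qquad|t_{1-e,1}|\sim h_j.$$
By \eqref{norm}, $\|FD_{(e,f)}\|\sim\gamma_j$ and $\|FD_{(1-e,f)}\|\sim h_j$ for both $f$.

For a matrix $T$ of determinant one and large norm, the quadratic form $\xi\mapsto\det(\xi,T\xi)$ has norm $\sim\|T\|$. So we can choose a unit vector $\xi$ with $|\eta|\sim\|F\|$ and $|B_\theta|=|\det(\xi,FD_\theta\xi)|\sim\|FD_\theta\|$ for all four $\theta$. Up to $O(1)$, we then have
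$$\beta=L=A=0,\qquad a=w,\qquad R=m_{j+1}-w,\qquad Z=\Lambda=2m_j+m_{j+1}-2w\pm w.$$
The value $2t_{e0}/B_{e0}$ of $\varepsilon$ is small. Thus the marking is $(w/2)$-clear. Its label does not depend on $E$, and its state varies by $O(1)$.

At $E_*$ all successors are $(w/2)$-clear. Indeed, suppose that the successor of level $j'$ is regular. Its trace $t_{s0}$ must be the vanishing one, so $|t_{1-s,1}|=h_{j'}$. By \eqref{read} and \eqref{sizes}, $\{a,|\alpha|\}=\{w,\ m_{j'+1}-w\}$ up to $O(1)$. By induction, Lemma \ref{step} and Remark \ref{compare} now show that at the level of $I'$ all $E\in I'\cap\Sigma$ have $(w/2)$-clear markings. These have a common label and, up to $O(1)$, a common state.

\emph{Step 3: an outer anchor with $\alpha>0$.} We prescribe a bounded number of further digits, keeping $a,|\alpha|\gtrsim g$. Errors $O(1)$ are then negligible. One step with $\sigma=1$ gives $\alpha\gtrsim g$, for either kind of anchor. From then on we stop as soon as the anchor is outer.

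At an inner anchor with $\alpha>0$, \eqref{map} reads
$$\alpha'=\delta+\sigma a,\qquad\delta'=2\alpha+(1-\sigma)a,\qquad a'=a.$$
Two steps with $\sigma=1$ give $\alpha\ge a$ and $\delta\ge2a$. Further inner steps of either sign preserve these inequalities. So we may use Lemma \ref{anchor}(ii) to reach an outer anchor.

\emph{Step 4: an irrational direction.} By Lemma \ref{anchor}(i) we can keep the anchor outer for any prescribed number $t$ of steps. By \eqref{map}, each of them multiplies the positive column vector with entries $M-A,\alpha,a$ by
$$\begin{pmatrix}1&0&2\\1&0&0\\0&1&0\end{pmatrix}.$$
This matrix is primitive, with Perron vector $(\chi^2,\chi,1)$. The entries of this vector are rationally independent, because $\chi$ has degree three.

There are finitely many products of at most $i_0$ matrices $\Phi$, and their rows are nonzero integer vectors. None of these rows annihilates $(\chi^2,\chi,1)$ or $(\chi,\chi^2,1)$. Fix $t$ large in terms of $i_0$. Then, whatever the next $i_0$ digits are, all coordinates of the next $i_0$ states have modulus at least $cg-C$. For large $n$ this exceeds $\mu_{i_0}$. By Lemma \ref{step} these markings are $\mu_{i_0}$-clear, as required.
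\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Propositions \ref{rare} and \ref{start}, every band $I\subset\cK$ of large level contains a Borel set of good energies of measure at least $c\,\cN(I)$. Let $\mathcal G$ be the union of these sets. The bands form refining partitions up to null sets, and those in $\cK$ shrink to points. By the martingale convergence theorem, the relative measure of $\mathcal G$ in the bands containing $E$ tends to $\mathbf 1_{\mathcal G}(E)$ for $\cN$-almost every $E\in\cK$. The limit is at least $c$, so it equals $1$.

The set $\cO$ is a countable union of compact intervals, and $\Sigma\setminus\cO$ is finite. Let $\zeta$ increase to $\sqrt2$ along a sequence. We obtain a Borel set of $\cN$-measure zero outside which every energy of $\Sigma$ is good for all these $\zeta$.

By the definition of $\cN$ and the shift invariance of $\mathbb P$, this set is null for all spectral measures of $H_\omega$, for almost every $\omega$. Fix such an $\omega$. By (F3) and Proposition \ref{decay}, its spectral measures are carried by eigenvalues. Every eigenvalue is an atom of a spectral measure, so it lies outside the null set. Proposition \ref{decay} with $\log_2\zeta>b$ gives the stated decay.
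\hfill$\Box$

\begin{thebibliography}{99}
\small
\bibitem{Al} J.-P. Allouche, Schr\"odinger operators with Rudin--Shapiro potentials are not palindromic, J. Math. Phys. 38 (1997), 1843--1848.
\bibitem{BaG} M. Baake, U. Grimm, Aperiodic Order, Vol. 1, Cambridge University Press, 2013.
\bibitem{BG1} A. Bovier, J.-M. Ghez, Spectral properties of one-dimensional Schr\"odinger operators with potentials generated by substitutions, Comm. Math. Phys. 158 (1993), 45--66.
\bibitem{BG2} A. Bovier, J.-M. Ghez, Remarks on the spectral properties of tight binding and Kronig--Penney models with substitution sequences, arXiv:cond-mat/9402102.
\bibitem{CL} R. Carmona, J. Lacroix, Spectral Theory of Random Schr\"odinger Operators, Birkh\"auser, 1990.
\bibitem{D1} D. Damanik, Gordon-type arguments in the spectral theory of one-dimensional quasicrystals, arXiv:math-ph/9912005.
\bibitem{D2} D. Damanik, Strictly ergodic subshifts and associated operators, arXiv:math/0509197.
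\bibitem{DGY} D. Damanik, A. Gorodetski, W. Yessen, The Fibonacci Hamiltonian, Invent. Math. 206 (2016), 629--692.
\bibitem{DS} D. Damanik, N. Strungaru, Pseudorandomness and diffraction, arXiv:2608.28917.
\bibitem{DJR} M. Dulea, M. Johansson, R. Riklund, Localization of electrons and electromagnetic waves in a deterministic aperiodic system, Phys. Rev. B 45 (1992), 105--114.
\bibitem{HLL} W. He, T. Lakrec, E. Lindenstrauss, Affine random walks on the torus, arXiv:2003.03743.
\bibitem{HKS} A. Hof, O. Knill, B. Simon, Singular continuous spectrum for palindromic Schr\"odinger operators, Comm. Math. Phys. 174 (1995), 149--159.
\bibitem{J} R. Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, J. Differential Equations 61 (1986), 54--78.
\bibitem{KKT} M. Kohmoto, L. Kadanoff, C. Tang, Localization problem in one dimension: mapping and escape, Phys. Rev. Lett. 50 (1983), 1870--1872.
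\bibitem{KR} L. Kroon, R. Riklund, Absence of localization in a model with correlation measure as a random lattice, Phys. Rev. B 69 (2004), 094204.
\bibitem{Le} D. Lenz, Singular spectrum of Lebesgue measure zero for one-dimensional quasicrystals, Comm. Math. Phys. 227 (2002), 119--130.
\bibitem{LL} Q. Liu, Y. Lv, The Hausdorff dimension of the spectrum of the Thue--Morse Hamiltonian, arXiv:2609.12782.
\bibitem{LQY} Q. Liu, Y. Qu, X. Yao, ``Mixed spectral nature'' of Thue--Morse Hamiltonian, arXiv:1512.08011.
\bibitem{LTWW} Q. Liu, B. Tan, Z. Wen, J. Wu, Measure zero spectrum of a class of Schr\"odinger operators, J. Stat. Phys. 106 (2002), 681--691.
\bibitem{NN} Q. Niu, F. Nori, Renormalization-group study of one-dimensional quasiperiodic systems, Phys. Rev. Lett. 57 (1986), 2057--2060.
\bibitem{Ru} W. Rudin, Some theorems on Fourier coefficients, Proc. Amer. Math. Soc. 10 (1959), 855--859.
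\end{thebibliography}

\end{document}
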